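\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\hopt}{\widehat{\mathrm{OPT}}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Probe}{\mathsf{Probe}}
\DeclareMathOperator{\avg}{avg}
\newcommand{\smparagraph}[1]{\par\addvspace{0.2cm}\noindent\textbf{#1}}

\title{Fully Dynamic Matching Size:\\ $4/3$-Approximation in $m^{1/4}$ Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(3/2+\epsilon)$-approximate maximum matching of a fully dynamic graph can be maintained in
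$O(m^{1/4})$ update time [Bernstein and Stein, SODA 2016]. For a decade this factor has hardly
moved, even for algorithms that only estimate the size of the matching. The one improvement we know
of at this update time is by a very small constant, and is limited to bipartite graphs [Behnezhad,
SODA 2023].

We give a randomized algorithm that maintains a $(4/3+\epsilon)$-approximation of the maximum
matching size of a general graph in $\Ot(\min\{m^{1/4},\sqrt{\Delta}\})$ amortized update time,
against an adaptive adversary. On bipartite graphs the factor is $\sqrt5-1+\epsilon\approx1.236$.
So the estimate is about $75\%$ and $80.9\%$ of the optimum, respectively, in place of $66.7\%$.

The main idea is that the part of a vertex cover responsible for the dense regions of a graph is
determined by a small sample of vertices. This allows us to search for an optimal cover while
evaluating each candidate only on a sample.
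\end{abstract}

\section{Introduction}

In the fully dynamic matching problem, a graph with $n$ vertices, at most $m$ edges and maximum
degree at most $\Delta$ undergoes edge insertions and deletions. The task is to keep track of a
large matching, or of its size. Research on the problem is organized around three benchmarks. A
$2$-approximation takes polylogarithmic or constant time per update \cite{BGS,Sol}, a
$(3/2+\epsilon)$-approximation takes $O(m^{1/4})$ time \cite{BS15,BS16}, and a
$(1+\epsilon)$-approximation takes $O(\sqrt m)$ time \cite{GP}.

Onak and Rubinfeld \cite{OR} asked whether the first factor can be improved in polylogarithmic time.
Behnezhad, {\L}{\k{a}}cki and Mirrokni \cite{BLM} went below $2$ in $O(\Delta^\epsilon)+
\mathrm{polylog}\,n$ time by running a second greedy matching on top of a first one; see also
\cite{BK}. For the \emph{size} of the matching, the second stage can be simulated in sublinear time.
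This led to polylogarithmic update time \cite{Beh23,BKSW}, with factor $1+1/\sqrt2+\epsilon\approx
1.707$ in general graphs \cite{ABR}. The third benchmark has been beaten for the size as well:
Bhattacharya, Kiss and Saranurak \cite{BKS} obtain a $(1+\epsilon)$-approximation in
$m^{1/2-\Omega_\epsilon(1)}$ time, where the saving in the exponent is small and vanishes with
$\epsilon$.

The middle benchmark has been more rigid. It rests on a sparsifier, the edge degree constrained
subgraph (EDCS), for which $3/2$ is tight. The hard examples for sparsifiers at this factor come from
Ruzsa--Szemer\'edi graphs \cite{GKK}. Behnezhad \cite{Beh23} showed that the size can be
approximated within $3/2-c$ in bipartite graphs in essentially the same time, for a very small
constant $c>0$. We know of no such result for general graphs. This raises the following question.

\begin{quote}
\emph{With $\Ot(m^{1/4})$ time per update, can the size of the maximum matching be approximated
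substantially better than $3/2$?}
\end{quote}

We show that it can, in general graphs too.

\begin{theorem}\label{thm:main}
For any constant $\epsilon\in(0,1)$, there is a randomized fully dynamic algorithm that, with high
probability, maintains a $(4/3+\epsilon)$-approximation of the size of the maximum matching in
amortized update time $\Ot(\min\{m^{1/4},\sqrt\Delta\})$. If the graph is bipartite, the
approximation factor is $\sqrt5-1+\epsilon$. Both guarantees hold against an adaptive adversary.
\end{theorem}

Here an $\alpha$-approximation of $\mu$ is a number in $[\mu/\alpha,\mu]$. The graph starts empty,
initialization takes $\Ot(n)$ time, and the bounds $m,\Delta$ and the bipartition (if any) are given.
The notation $\Ot$ hides polylogarithmic factors in $n$ and a dependence on $\epsilon$, which we have
not tried to keep small.

Theorem~\ref{thm:main} is about the size only. It does not maintain the edges of a matching, and it
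does not settle the question of Onak and Rubinfeld for explicit matchings.

\section{Our Techniques}

This section is informal. Think of $G$ as bipartite with maximum matching size $\mu=\Theta(n)$. We
can then recompute our estimate once every $\epsilon n$ updates \cite{GP}, so each recomputation may
take $\Ot(n\sqrt\Delta)$ time. We also maintain an EDCS $H$ of maximum degree $\beta=\sqrt\Delta$.
We can afford to read all of $H$. Call the remaining edges of $G$ \emph{hidden}.

Our access to the hidden edges is the local oracle for random greedy maximal matching \cite{Beh21}.
For any subgraph that we can describe explicitly, it reports the mate of a typical vertex in
$\Ot(\Delta)$ time. The algorithms of \cite{Beh23,BKSW,ABR} call this oracle on polylogarithmically
many vertices. A maximal matching loses a factor of two, and much of it may be wasted on vertices
that $H$ already serves well. The difficulty is to tell the oracle which vertices to avoid.

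Suppose we knew a minimum vertex cover $C$ of $G$ on a random $\Theta(1/\beta)$ fraction of the
vertices. A neighbor of a sampled vertex outside $C$ must be in $C$. Starting from this observation we
can list a set $K$, almost contained in $C$, that covers nearly all edges of $H$. We call $K$ the
\emph{core}. (This is the graph container idea of Kleitman and Winston \cite{KW}; sampling is used
in the same way in \cite{GGR}.) Since $K$ is almost contained in $C$, we have $\mu\approx|K|+\mu(G-K)$,
and there are two ways to bound the last term from below.
\begin{itemize}
\item Use a maximal matching of $G-K$. This gives a total of at least $|K|+(\mu-|K|)/2=(\mu+|K|)/2$.
\item Use a maximum matching of $H-K$. The EDCS conditions imply that a hidden matching avoiding $K$
has at most $|K|/2$ edges, so this gives a total of at least $\mu-|K|/2$.
\end{itemize}
One of the two is at least $3\mu/4$. In bipartite graphs we do better by first spreading a fractional
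matching evenly over $H-K$, and then letting the oracle fill the capacity that remains.

Of course we do not know $C$. We search for it by online gradient descent on a vector of vertex
prices. In each round, the current prices propose a cover, the cover yields a core, and the core
yields a bounded-degree subgraph whose uncovered edges update the prices. After the first round, the
prices depend on hidden edges, and writing them all down would cost $n\Delta$. However, the next core
needs only $O(n/\beta)$ of them, and each can be evaluated locally in $\Ot(\Delta)$ time on average.
Also, the oracle consults only the explicit core and explicit capacities, so its calls are never
nested. The total cost is $\Ot(n\beta+n\Delta/\beta)=\Ot(n\sqrt\Delta)$.

For general graphs we form the cores in the bipartite double cover. To handle odd sets we use the
familiar device of keeping edge weights small outside a matching (see \cite{BS16,ABR}).

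\section{Preliminaries}

We write $\mu(G)$ for the size of a maximum matching of $G$, and $a^+$ for $\max\{a,0\}$. For a
nonnegative vector $x$ on the edges, $x(v)$ is its sum over the edges at $v$ and $|x|$ is its total.
It is a \emph{fractional matching} if $x(v)\le1$ for all $v$. For $y:V\to[0,1]$ define edge weights
\[
w_y(uv)=(1-y(u)-y(v))^+,
\]
and let $w_y(F)$ be the total weight of an edge set $F$.

A subgraph $H$ of $G$, with degrees $d(\cdot)$, is a \emph{$(\beta,\delta)$-EDCS} \cite{BS15} if
\[
d(u)+d(v)\le\beta\ \text{ for } uv\in H,
\qquad
d(u)+d(v)\ge(1-\delta)\beta\ \text{ for } uv\in G\setminus H .
\]

The \emph{double cover} $\widehat G$ has vertex set $\widehat V=\{v_L,v_R:v\in V\}$, and has the edges
$u_Lv_R$ and $v_Lu_R$ for each edge $uv$ of $G$. We say that these two edges \emph{project} to $uv$.
Both copies of a vertex or an edge inherit its price or weight. If $H$ is a $(\beta,\delta)$-EDCS of
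$G$, then $\widehat H$ is one of $\widehat G$.

\begin{lemma}\label{lem:round}
Let $x$ be a fractional matching of a graph $F$, and let $x^0$ be a convex combination of matchings
of $F$. If $x(e)\le x^0(e)+\delta^2$ for every edge $e$, then $(1-\delta)x$ is a convex combination of
matchings of $F$.
\end{lemma}
\begin{proof}
By Edmonds' theorem \cite{Edm}, it suffices to check that $(1-\delta)x$ puts at most $(s-1)/2$ inside
each set of odd size $s$. If $s\ge1/\delta$, it puts at most $(1-\delta)s/2\le(s-1)/2$. Otherwise $x$
puts at most $\frac{s-1}2+\delta^2\binom s2\le(1+\delta)\frac{s-1}2$, which also suffices.
\end{proof}

\section{A Static Algorithm}\label{sec:static}

Until Section~\ref{sec:update}, $G$ is a fixed graph with $N=O(n)$ vertices and maximum degree at most
$D\le N$, and $\mu=\mu(G)$. Logarithms and failure probabilities still refer to $n$. Let $\delta$ be a small
constant with $1/\delta$ an integer, and let $H$ be a $(\beta,\delta)$-EDCS of $G$ with
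$\beta\ge16\delta^{-4}$. Running times treat $\delta$ as a constant, whereas in error terms
$O(\delta)$ hides only an absolute constant. Set
\[
b=\delta^{-5},\qquad r=16\delta^{-4},\qquad \sigma=\delta^5/256,\qquad
T=256\delta^{-6},\qquad q=256\delta^{-7},
\]
and $\Theta=\{1/q,2/q,\dots,1\}$. Averages over $\theta$ are taken over $\Theta$.

We use two subroutines. The first is our only access to edges outside $H$. It finds a bounded-degree
subgraph that behaves like a maximal fractional matching under given vertex capacities. The proof is
in Appendix~\ref{app:probe}.

\begin{lemma}\label{lem:probe}
Let $c:\widehat V\to[0,1]$ be given explicitly. There is a random subgraph $Y=\Probe(c)$ of
$\widehat G$, of maximum degree at most $b$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $M$ be any fixed matching of $\widehat G$. There is a nonnegative vector $z$ supported on
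$Y$ with $z(v)\le c(v)$ for all $v$ and $z(e)\le\delta^2$ for all $e\notin M$. Call an edge of $M$
\emph{missed} if both its endpoints have $z(v)<c(v)-2\delta$. The expected number of missed edges is
at most $5\delta N$.
\item There are random variables $Q(v)$ with $\sum_v\E[Q(v)]=\Ot(ND)$ such that, with high
probability, each request for the edges of $Y$ at a vertex $v$ can be answered in time $\Ot(1+Q(v))$
from the adjacency lists of $G$.
\end{enumerate}
\end{lemma}

The second subroutine is needed only for bipartite graphs. It is the weighted EDCS of \cite{BS15}; a
proof is included in Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:balanced}
Given a subgraph $\Gamma$ of $\widehat H$, in $O(N\beta)$ time we can assign nonnegative integer
multiplicities to its edges so that the resulting degrees $g$ satisfy $g(u)+g(v)\ge b-1$ for every
edge $uv$ of $\Gamma$, and $g(u)+g(v)\le b$ for every edge of positive multiplicity.
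\end{lemma}

Dividing each positive multiplicity by $\max\{g(u),g(v)\}$ gives a fractional matching of $\Gamma$
whose support has maximum degree at most $b$. We call it the \emph{balanced matching} of $\Gamma$.

\smparagraph{Intuitive explanation of the algorithm.} Prices $y$ define, for each threshold $\theta$,
a candidate cover of $\widehat G$:
\[
C_\theta=\{v_L: y(v)\ge\theta\}\cup\{v_R: y(v)>1-\theta\}.
\]
Each candidate gives a core, and the cores give a sparse graph $E_t$. We then take a heavy matching
of $E_t$ together with a light random sample of $H$. Prices rise at the vertices that these edges
overload, and fall at the underloaded ones. Algorithm~1 is stated as a computation on the whole graph,
but it is never carried out in full; Section~\ref{sec:local} shows how to estimate its output.

\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Algorithm 1.} Start with $y_1\equiv0$. For $t=1,\dots,T$, write $y=y_t$ and do the following
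with fresh randomness.
\begin{enumerate}[itemsep=1pt]
\item Form $S\subseteq\widehat V$ by taking each vertex independently with probability
$p=1/(\delta^2\beta)$.
\item For each $\theta\in\Theta$:
\begin{enumerate}[itemsep=0pt]
\item Let $K'_\theta$ be the set of $\widehat H$-neighbors of $S\setminus C_\theta$. The \emph{core}
$K_\theta$ consists of $K'_\theta$ and all vertices with more than $\delta\beta$
$\widehat H$-neighbors outside $K'_\theta$.
\item In the bipartite case, let $X_\theta$ be the balanced matching of $\widehat H-K_\theta$. In the
general case, let $X_\theta=0$.
\item Let $c_\theta(v)=0$ on $K_\theta$ and $c_\theta(v)=1-X_\theta(v)$ elsewhere. Let
$Y_\theta=\Probe(c_\theta)$.
\end{enumerate}
\item Let $f(v)=\frac12\avg_\theta|\{v_L,v_R\}\cap K_\theta|$. Let $M_H$ be a matching of $H$, using
only edges with $w_f>0$, whose $w_f$-weight is at least $1-\delta$ times the maximum.
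\item Let $E_t$ consist of $M_H$ and the projections of all $Y_\theta$ and of the supports of all
$X_\theta$. Let $M_t$ be a matching of $E_t$ whose $w_y$-weight is at least $1-\delta$ times the
maximum.
\item Repeat $r$ times: mark each edge of $H$ with probability $1/(2\beta)$, and keep the marked edges
adjacent to no other marked edge. Let $R_t$ be the set of edges kept at least once.
\item Let $x_t$ equal $\mathbf 1_{M_t}+\delta^2\mathbf 1_{R_t}$ on edges with $w_y>0$, and $0$
elsewhere. Set
\[
\Phi_t=\textstyle\sum_v y(v)+w_y(M_t)+\delta^2w_y(R_t),
\]
and let $y_{t+1}(v)$ be the point of $[0,1]$ closest to $y(v)+\sigma(x_t(v)-1)$.
\end{enumerate}
Return $\Phi=\frac1T\sum_t\Phi_t$.
\end{minipage}}\medskip

All prices are multiples of $\sigma\delta^2=1/q$. Hence each copy of $v$ lies in $C_\theta$ for exactly
a $y(v)$ fraction of the thresholds, and each copy of an edge $e$ has no endpoint in $C_\theta$ for
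exactly a $w_y(e)$ fraction of them.

\section{Approximation Factor of Algorithm 1}

Let $\rho=3/4$ in the general case and $\rho=(1+\sqrt5)/4=1/(\sqrt5-1)$ in the bipartite case. This
section proves the following.

\begin{proposition}\label{prop:approx}
We always have $0\le\Phi\le\mu+2\delta N$. Moreover, $\E[\Phi]\ge\rho\mu-O(\delta)N$.
\end{proposition}

\subsection{The Upper Bound}

This is the regret bound of online gradient descent \cite{Zin}. Since $x_t$ is supported on edges of
positive weight,
\[
\Phi_t=|x_t|+\sum_v y_t(v)\,(1-x_t(v)).
\]
Fix $v$ and $y^*\in[0,1]$, and put $g_t=1-x_t(v)$. As $R_t$ has maximum degree at most $r$, we have
$|g_t|\le16\delta^{-2}$. The update rule gives
\[
(y_{t+1}(v)-y^*)^2\le(y_t(v)-y^*)^2-2\sigma g_t\,(y_t(v)-y^*)+\sigma^2g_t^2 .
\]
Summing over $t$, we get $\frac1T\sum_t g_t(y_t(v)-y^*)\le\frac1{2\sigma T}+128\sigma\delta^{-4}=\delta$.
Let $\bar x=\frac1T\sum_tx_t$, and take $y^*=1$ if $\bar x(v)>1$ and $y^*=0$ otherwise. Summing over $v$,
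\[
\Phi\le|\bar x|-\sum_v(\bar x(v)-1)^++\delta N .
\]
Lower $\bar x$ at each overloaded vertex in turn until its load is $1$. This leaves a fractional
matching $x\le\bar x$ with $|x|\ge\Phi-\delta N$. On every edge, $x$ exceeds
$\frac1T\sum_t\mathbf 1_{M_t}$ by at most $\delta^2$. Lemma~\ref{lem:round} gives
$(1-\delta)|x|\le\mu$, and $|x|\le N/2$. Therefore $\Phi\le\mu+2\delta N$.

\subsection{Properties of the Cores}

For the lower bound, fix a round $t$ and condition on all earlier rounds, so that $y=y_t$ is fixed.
Fix a maximum matching $\opt$ of $G$. Its double cover $\hopt$ has $2\mu$ edges. Among the edges of
$\hopt$ with no endpoint in $K_\theta$, let $e_\theta$ count those in $\widehat H$ and let $h_\theta$
count the others. Then
\begin{equation}\label{eq:count}
|K_\theta|+e_\theta+h_\theta\ge2\mu .
\end{equation}
We also define
\[
k=\tfrac12\avg_\theta|K_\theta|,\qquad
\xi=\tfrac12\avg_\theta|K_\theta\setminus C_\theta|,\qquad
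\val=\sum_vy(v)+\max_{M}w_y(M),
\]
where $M$ ranges over the matchings of $E_t$. Our first lemma says that the cores lie almost inside the
candidate covers, unless these leave many edges of $H$ uncovered. In that case $R_t$ compensates.

\begin{lemma}\label{lem:inside}
$\E[\xi]\le\E[\delta^2w_y(R_t)]+\delta N$.
\end{lemma}
\begin{proof}
Fix $\theta$. Let $a(u)$ be the number of $\widehat H$-neighbors of $u$ outside $C_\theta$, and let
$U_\theta$ be the number of edges of $\widehat H$ with no endpoint in $C_\theta$. First,
\[
\E|K'_\theta\setminus C_\theta|\le\sum_{u\notin C_\theta}p\,a(u)=2pU_\theta .
\]
Next, the expected number of $\widehat H$-adjacent ordered pairs $(u,v)$ with $u\notin K'_\theta$ and
$v\notin C_\theta$ is $\sum_ua(u)(1-p)^{a(u)}\le2N/p$. Each vertex of
$K_\theta\setminus(K'_\theta\cup C_\theta)$ is the second entry of more than $\delta\beta$ such pairs.
So there are at most $2N/(p\delta\beta)=2\delta N$ of these vertices in expectation. As
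$\avg_\theta U_\theta=2w_y(H)$, we obtain
\[
\E[\xi]\le\frac{2w_y(H)}{\delta^2\beta}+\delta N .
\]
An edge of $H$ is adjacent to fewer than $\beta$ others, so each repetition in Step~5 keeps it with
probability at least $1/(4\beta)$. Since $r\le\beta$, it lies in $R_t$ with probability at least
$r/(8\beta)$. Thus $\E[\delta^2w_y(R_t)]\ge2w_y(H)/(\delta^2\beta)$.
\end{proof}

The second lemma adapts the usual counting argument for an EDCS.

\begin{lemma}\label{lem:hidden}
For every $\theta$, we have $h_\theta\le|K_\theta|/2+4\delta N$.
\end{lemma}
\begin{proof}
Let each endpoint $v$ of an edge counted by $h_\theta$ send a charge of $1/(\beta-d(v))$ to each of its
$\widehat H$-neighbors in $K_\theta$. Such a neighbor $u$ has $d(u)\le\beta-d(v)$, so it receives at
most $1$ in total. Since $v\notin K_\theta$, at most $\delta\beta$ of its neighbors lie outside
$K_\theta$. With $a=d(v)/\beta<1$, the vertex $v$ therefore sends at least
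$\frac{a-\delta}{1-a}=\frac{1-\delta}{1-a}-1$. The endpoints of an edge outside $\widehat H$ have
$a+a'\ge1-\delta$. By convexity, together they send at least
\[
\frac{4(1-\delta)}{2-a-a'}-2\ge\frac{4(1-\delta)}{1+\delta}-2\ge2-8\delta .
\]
Hence $(2-8\delta)h_\theta\le|K_\theta|$, and the claim follows from $h_\theta\le N$.
\end{proof}

\subsection{Combining the Thresholds}

Give each edge of $\widehat E_t$ a capacity. In the bipartite case all capacities are $1$. In the
general case, edges of $\hopt$ have capacity $1$ and all other edges have capacity $\delta^2$. Call a
fractional matching of $\widehat E_t$ \emph{feasible} if it respects these capacities.

\begin{lemma}\label{lem:combine}
Suppose that for every $\theta$ there is a feasible fractional matching of size $A_\theta$ that puts
no load on $K_\theta$. Then $\val+\xi\ge k+\frac12\avg_\theta A_\theta-\delta N$.
\end{lemma}
\begin{proof}
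Let $W$ be the largest $w_y$-weight of a feasible fractional matching, and write $\kappa(e)$ for the
capacities. By linear programming duality there is $\lambda:\widehat V\to\mathbb R_{\ge0}$ with
\[
W=\sum_{v\in\widehat V}\lambda(v)+\sum_{uv\in\widehat E_t}\kappa(uv)\,
\big(w_y(uv)-\lambda(u)-\lambda(v)\big)^+ .
\]
Put $y'=\min\{1,y+\lambda\}$ on $\widehat V$. Draw a real $\tau$ uniformly from $(0,1)$, and let
\[
C'=\{v_L:y'(v_L)\ge\tau\}\cup\{v_R:y'(v_R)>1-\tau\}.
\]
Then $\theta=\lceil q\tau\rceil/q$ is uniform in $\Theta$, and $C_\theta\subseteq C'$ almost surely. A
vertex $v$ is in $C'$ with probability $y'(v)$. An edge $uv$ has no endpoint in $C'$ with probability
$(1-y'(u)-y'(v))^+\le(w_y(uv)-\lambda(u)-\lambda(v))^+$. So if $B$ is the total capacity of the edges
with no endpoint in $C'$, then
\[
2\sum_{v\in V}y(v)+W\ge\E_\tau\big[|C'|+B\big].
\]
The fractional matching given for $\theta$ avoids $K_\theta$, so $A_\theta\le|C'\setminus K_\theta|+B$.
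Also $|C'\cap K_\theta|\ge|K_\theta|-|K_\theta\setminus C_\theta|$. Adding these and averaging,
\[
\sum_{v\in V}y(v)+W/2\ge k+\tfrac12\avg_\theta A_\theta-\xi .
\]
Finally, take a feasible fractional matching of weight $W$ and average it over the two copies of each
edge. This gives a fractional matching of $E_t$ of weight $W/2$. In the bipartite case it is a convex
combination of matchings. In the general case Lemma~\ref{lem:round} applies, with $x^0$ the indicator
of $\opt\cap E_t$. Either way, $E_t$ has a matching of weight at least $(1-\delta)W/2\ge W/2-\delta N$.
\end{proof}

From now on, $z_\theta$ is the vector that Lemma~\ref{lem:probe} provides for $Y_\theta$ and the matching
$\hopt$, and $m_\theta$ is the number of missed edges. Thus $\E[m_\theta]\le5\delta N$, and
$X_\theta+z_\theta$ is a feasible fractional matching that puts no load on $K_\theta$.

\subsection{General Graphs}

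\begin{lemma}\label{lem:general}
In the general case, $\E[\val+\xi]\ge\frac34\mu-O(\delta)N$.
\end{lemma}
\begin{proof}
We prove two bounds. For the first, note that each edge of $\hopt$ that avoids $K_\theta$ and is not
missed has an endpoint with $z_\theta(v)\ge1-2\delta$. By \eqref{eq:count},
$|z_\theta|\ge(2\mu-|K_\theta|-m_\theta)/2-\delta N$. Lemma~\ref{lem:combine} gives
\begin{equation}\label{eq:first}
\val+\xi\ge\frac{\mu+k}2-\frac14\avg_\theta m_\theta-2\delta N .
\end{equation}

The second bound uses $M_H\subseteq E_t$. We have $\sum_vf(v)=k$. Also $\sum_v(f(v)-y(v))^+\le\xi$,
because $y(v)=\frac12\avg_\theta|\{v_L,v_R\}\cap C_\theta|$. Since
$w_y(M_H)\ge w_f(M_H)-\sum_v(y(v)-f(v))^+$,
\[
\val\ge\sum_v\min\{y(v),f(v)\}+w_f(M_H)\ge k-\xi+w_f(\opt\cap H)-\delta N .
\]
An edge $uv\in\opt\cap H$ satisfies $1\le f(u)+f(v)+w_f(uv)$. An edge $uv\in\opt\setminus H$ satisfies
$1\le f(u)+f(v)+\frac12\avg_\theta j_\theta$, where $j_\theta$ is the number of its two copies that
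avoid $K_\theta$. Summing over $\opt$ gives $\mu\le k+w_f(\opt\cap H)+\frac12\avg_\theta h_\theta$. By
Lemma~\ref{lem:hidden}, the last term is at most $k/2+2\delta N$. Hence
\begin{equation}\label{eq:second}
\val+\xi\ge\mu-\frac k2-3\delta N .
\end{equation}
Average \eqref{eq:first} and \eqref{eq:second}, so that $k$ cancels, and take expectations.
\end{proof}

\subsection{Bipartite Graphs}

\begin{lemma}\label{lem:bip}
In the bipartite case, $\E[\val+\xi]\ge\rho\mu-O(\delta)N$.
\end{lemma}
\begin{proof}
Let $\eta=1-\rho=(3-\sqrt5)/4$. This number satisfies $\sqrt{2\eta}=1-2\eta$. Fix $\theta$. We
distribute the size of $X_\theta+z_\theta$ among the vertices as credit, and show that the edges of
$\hopt$ collect enough of it.

For $a\in[0,1]$ let $\ell(a)=a/\max\{a,1-a\}$. Define
\[
\pi(a)=\min\Big\{\frac12,\frac{\eta}{1-\ell(a)}\Big\}\ \text{ for }a<\tfrac12,\qquad
\pi(\tfrac12)=\tfrac12,\qquad \pi(a)=1-\pi(1-a)\ \text{ for }a>\tfrac12 .
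\]
The functions $\ell$, $\pi$ and $\psi=\pi\ell$ are nondecreasing and Lipschitz, with absolute constants.

For $v\notin K_\theta$ put $a_v=g(v)/b$, where $g$ is the degree function of Lemma~\ref{lem:balanced}.
On the support of $X_\theta$ we have $g(u)+g(v)\in\{b-1,b\}$. It follows that
$\ell(a_v)\le X_\theta(v)\le\ell(a_v)+O(1/b)$. Give $v$ the credit
\[
\pi(a_v)X_\theta(v)+z_\theta(v)/2 .
\]
On the support of $X_\theta$ we have $a_u+a_v\le1$, and so $\pi(a_u)+\pi(a_v)\le1$. The total credit is
therefore at most $|X_\theta+z_\theta|$.

Consider an edge $uv$ counted by $e_\theta$. It lies in $\widehat H-K_\theta$, so $a_u+a_v\ge1-1/b$. For
$a\le1/2$,
\[
\psi(a)+\psi(1-a)=1-\pi(a)(1-\ell(a))\ge1-\eta .
\]
So $u$ and $v$ together have credit at least $\rho-O(\delta)$.

Now consider an edge counted by $h_\theta$ that is not missed. One of its endpoints $v$ has
$z_\theta(v)\ge1-X_\theta(v)-2\delta$. Writing $\pi$ and $\ell$ for the values at $a_v$, the credit of $v$
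is at least $\pi\ell+(1-\ell)/2-O(\delta)$. If $\pi\ge1/2$, then $\pi\ell+(1-\ell)/2\ge1/2$. Otherwise
$\ell=1-\eta/\pi$, and
\[
\pi\ell+\frac{1-\ell}2=\pi+\frac{\eta}{2\pi}-\eta\ge\sqrt{2\eta}-\eta=1-3\eta .
\]
As $1-3\eta<1/2$, in both cases the credit is at least $1-3\eta-O(\delta)=\rho-2\eta-O(\delta)$.

The edges of $\hopt$ are vertex disjoint, so we may add these bounds:
\begin{align*}
|K_\theta|+|X_\theta+z_\theta|
&\ge|K_\theta|+\rho e_\theta+(\rho-2\eta)h_\theta-m_\theta-O(\delta)N\\
&=\rho\big(|K_\theta|+e_\theta+h_\theta\big)+\eta\big(|K_\theta|-2h_\theta\big)-m_\theta-O(\delta)N\\
&\ge2\rho\mu-m_\theta-O(\delta)N .
\end{align*}
The last step uses \eqref{eq:count} and Lemma~\ref{lem:hidden}. Now apply Lemma~\ref{lem:combine} and
take expectations.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
The upper bound was proved above, and $\Phi\ge0$ by definition. By the choice of $M_t$, we have
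$\Phi_t\ge\val-\delta N+\delta^2w_y(R_t)$. Lemma~\ref{lem:inside} then gives
$\E[\Phi_t]\ge\E[\val+\xi]-2\delta N$. By Lemmas~\ref{lem:general} and~\ref{lem:bip}, this is at least
$\rho\mu-O(\delta)N$ in every round.
\end{proof}

\section{Dynamic Implementation of Algorithm 1}

\subsection{Tools}

We use the following known results. The last goes back to \cite{BS16} (see also \cite{GSSU}), and we
prove the version we need in Appendix~\ref{app:missing}.

\begin{lemma}[\cite{DP}]\label{lem:dp}
For constant $\delta>0$, a matching with at least $1-\delta$ times the maximum weight can be computed in
linear time in any graph.
\end{lemma}

\begin{lemma}[\cite{EMR}]\label{lem:emr}
Fix $\delta$, $q$ and a degree bound. On graphs within that degree bound and with edge weights in
$[1/q,1]$, a deterministic distributed algorithm computes a matching with at least $1-\delta$ times the
maximum weight in $O(\log^*n)$ rounds.
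\end{lemma}

\begin{lemma}\label{lem:edcs}
Suppose $\delta\beta\ge20$. A $(\beta,\delta)$-EDCS of a fully dynamic graph of maximum degree $D$, starting
from the empty graph, can be maintained deterministically in amortized update time
$\Ot(1/\delta+D/(\delta^2\beta))$.
\end{lemma}

\subsection{Evaluating Algorithm 1 in Sublinear Time}\label{sec:local}

\begin{lemma}\label{lem:static}
Given $H$ and the adjacency lists of $G$, in time $\Ot(N\beta+ND/\beta)$ we can compute a number that,
with high probability, lies in $[\rho\mu-O(\delta)N,\ \mu]$.
\end{lemma}
\begin{proof}
For the analysis, regard all random choices as made in advance and revealed when needed.

In round $t$, the objects $K_\theta$, $X_\theta$, $c_\theta$, $f$, $M_H$ and $R_t$ depend on $y_t$ only
through its values on the sample $S$. Given those values, we compute them explicitly in $\Ot(N\beta)$
time, using Lemmas~\ref{lem:balanced} and~\ref{lem:dp}. For each $Y_\theta$ we only set up the oracle of
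Lemma~\ref{lem:probe}. We define $M_t$ as the output of Lemma~\ref{lem:emr} on the edges of $E_t$ of
positive weight, and evaluate it only locally.

It remains to evaluate $y_t$ on $S$. The graph $F_t=\bigcup_{i<t}(E_i\cup R_i)$ has constant maximum
degree. Listing its edges at a vertex $v$, with their origins, takes a constant number of oracle calls.
With high probability this takes time $\Ot(1+Q_t(v))$, where $Q_t(v)$ sums the variables of
Lemma~\ref{lem:probe}(ii) over the earlier oracles and the two copies of $v$. Thus
$\sum_v\E[Q_t(v)]=\Ot(ND)$.

The price $y_{i+1}(v)$ is determined by $E_i$, $R_i$ and $y_i$ within distance $O(\log^*n)$ of $v$ in
$E_i\cup R_i$. By induction, $y_t(v)$ can be computed by simulating the earlier rounds on a ball of
radius $O(T\log^*n)$ around $v$ in $F_t$. Such a ball has $2^{O(\log^*n)}=O(\log n)$ vertices, and each
vertex lies in $O(\log n)$ of these balls. The sample $S$ of round $t$ is independent of $F_t$ and $Q_t$.
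So the expected time to evaluate $y_t$ on $S$ is
\[
p\cdot\Ot\Big(\sum_v\E[1+Q_t(v)]\Big)=\Ot(ND/\beta).
\]

After round $T$, write $\Phi=\sum_v\phi(v)$, where
\[
\phi(v)=\frac1T\sum_t\Big(y_t(v)+\frac12\sum_{e\ni v}x_t(e)\,w_{y_t}(e)\Big).
\]
Each $\phi(v)$ is bounded by a constant and can be evaluated locally in the same way. By Hoeffding's
inequality, $O(\log n)$ random vertices estimate $\Phi$ within $\delta N$ with high probability, in
expected time $\Ot(D)$. We subtract $3\delta N$ from this estimate. By Proposition~\ref{prop:approx}, the
result is at most $\mu$ with high probability.

Since $0\le\Phi\le N$, we have $\Phi\ge\E[\Phi]-\delta N$ with probability at least $\delta$. Abort a run
that exceeds $4/\delta$ times the bound on its expected time. A run then finishes and returns at least
$\rho\mu-O(\delta)N$ with probability at least $\delta/2$. Return the largest result of
$O(\delta^{-1}\log n)$ independent runs, or $0$ if all are aborted.
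\end{proof}

\subsection{The Update Algorithm}\label{sec:update}

Now $G$ is the dynamic input graph. Assume that $1/\epsilon$ is an integer, put $\gamma=\epsilon^2$, and
choose $\delta$ so that the additive error in Lemma~\ref{lem:static} is at most $\gamma N$. For each power
of two $s\le n$ we run $O(\epsilon^{-1}\log n)$ independent instances of the following procedure. The
output is the largest of their estimates, or $0$ if all are negative.

\smparagraph{Step 1: Contracting vertices.} As in \cite{AKL,Kis}, at initialization we map each vertex to
one of $8s/\epsilon$ buckets uniformly at random. In the bipartite case each side has its own buckets.
Let $N\le16s/\epsilon$ be the number of buckets. We maintain the simple graph $G_1$ on the buckets obtained
by contraction, using a counter for parallel edges and discarding loops.

\smparagraph{Step 2: Bounding degrees.} Let $D=\min\{N,\lceil m/(\gamma N)\rceil,\Delta/\gamma\}$. Each
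vertex of $G_1$ marks $D$ of its edges, or all of them if it has fewer. When a marked edge is deleted, the
vertex marks another if it can. Let $G_2$ consist of the edges marked by both endpoints. We store its
adjacency lists in arrays. Each update to $G$ causes $O(1)$ updates to $G_2$.

\smparagraph{Step 3: Maintaining the EDCS.} We maintain a $(\beta,\delta)$-EDCS of $G_2$ by
Lemma~\ref{lem:edcs}, with $\beta=\max\{\lceil\sqrt D\rceil,16\delta^{-4}\}$.

\smparagraph{Step 4: Refreshing the estimate.} After every $\lceil\gamma N\rceil$ updates to $G$, we apply
Lemma~\ref{lem:static} to $G_2$ with fresh randomness. Until the next refresh, the estimate of the instance
is the result minus $\gamma N$. Before the first refresh it is $-\gamma N$.

\subsection{Correctness \& Running Time of Update Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Steps 1--3 take $\Ot(\sqrt D)$ amortized time per update. Step 4 takes $\Ot(N\sqrt D)$ time once per
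$\lceil\gamma N\rceil$ updates. Since $D=O(\min\{\sqrt m,\Delta\})$ and there are $O(\log^2n)$ instances, the
update time is as claimed.

Every refresh uses new random bits, so it succeeds with high probability whatever the adversary has seen.
We have $\mu(G_2)\le\mu(G_1)\le\mu(G)$, and an update changes $\mu(G_1)$ by at most one. So no instance
overestimates $\mu(G)$.

For the other direction we need a property of the contractions. Fix $s$ and a set $W$ of at most $2s$
vertices, and reveal their buckets one at a time. Each vertex collides with an earlier one with probability
at most $\epsilon/4$. By a Chernoff bound, more than $\epsilon s$ vertices do so with probability at most
$e^{-\epsilon s/6}$. There are at most $(n+1)^{2s}$ sets $W$ and $O(\epsilon^{-1}\log n)$ independent
instances, with a sufficiently large constant. So with high probability, for \emph{every} $s$ and $W$, some
instance has at most $\epsilon s$ colliding vertices. This event does not depend on the update sequence.

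Now consider any moment with $\mu=\mu(G)\ge1$. Choose $s\in[\mu,2\mu)$ and an instance that is good for the
vertex set of a maximum matching. Then $\mu(G_1)\ge\mu-\epsilon s$. At the last refresh of this instance,
$G$ had at most $m$ edges. It also had a maximum matching of size at most $\mu+\gamma N\le N/2$ (for
small $\epsilon$), and hence at most $N\Delta$ edges. So either $D=N$ and $G_2=G_1$ at that time, or $G_1$ had
at most $\gamma ND$ edges. In the second case at most $2\gamma N$ vertices had degree above $D$, and every edge
of $G_1\setminus G_2$ touched one of them. In both cases $\mu(G_2)\ge\mu(G_1)-2\gamma N$ at the refresh.

Adding the static error, the updates since the refresh and the subtraction in Step~4, the estimate is at least
\[
\rho(\mu-\epsilon s)-5\gamma N\ge(\rho-O(\epsilon))\mu .
\]
Before the first refresh $\mu(G_1)\le\gamma N$, so the same bound holds. Rescaling $\epsilon$ completes the proof.
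\end{proof}

\appendix

\section{Local Access to Hidden Edges}\label{app:probe}

We prove Lemma~\ref{lem:probe} using Behnezhad's analysis of the greedy matching oracle.

\begin{lemma}[\cite{Beh21}]\label{lem:beh}
Let $F$ be a graph of size polynomial in $n$, accessed by degree and neighbor queries. Consider its greedy
maximal matching under a uniformly random order of the edges. There are numbers $Q(v)$, depending on the
order, with $\sum_v\E[Q(v)]=O(|E(F)|\log n)$, and an oracle that reveals the order lazily and reports the mate
of any queried vertex. With high probability, each query at $v$ takes time $\Ot(1+Q(v))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:probe}]
Replace each $v\in\widehat V$ by clones $(v,1),\dots,(v,b)$. Call $(v,i)$ \emph{open} if $i\le b\,c(v)$. For
each edge $uv$ of $\widehat G$, draw $\delta^{-3}$ independent uniform pairs, each consisting of a clone of $u$
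and a clone of $v$. A pair is \emph{valid} if it was drawn and both its clones are open. We would like a greedy
matching of the valid pairs, but we cannot list them quickly. We use the two-layer construction of
\cite{Beh21} instead.

The graph $F$ has two vertices $a_1,a_2$ for each clone $a$. For each edge $uv$ of $\widehat G$, each clone $a$
of $u$ and each clone $a'$ of $v$, it has the edges $a_1a'_1,a_2a'_2$ if the pair is valid, and the edges
$a_1a'_2,a_2a'_1$ otherwise. We say that these edges \emph{come from} $uv$. Each $a_2$ also has $b^2D/\delta$
private leaves. Then $F$ is simple and has $O(ND)$ edges. Its degrees are known, and a neighbor query takes one
query to $G$ and $\Ot(1)$ time, with the pairs drawn when first needed.

Let $J$ be the random greedy matching of $F$. Let $Y$ consist of the edges of $\widehat G$ from which some edge
$a_1a'_1\in J$ comes. Then $Y$ has maximum degree at most $b$, and (ii) follows from Lemma~\ref{lem:beh}.

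For (i), first let $z(e)$ be $1/b$ times the number of edges $a_1a'_1\in J$ that come from $e$. Then
$z(e)\le\delta^{-3}/b=\delta^2$ and $z(v)\le c(v)$. Next, for each $e\in M\cap Y$, raise $z(e)$ until one of
its endpoints has $z(v)=c(v)$. These edges are vertex disjoint, and none of them is missed.

Call an edge of $J$ \emph{stray} if it has an endpoint in the second layer and is not a leaf edge. A vertex
$a_2$ is matched to a leaf whenever the first of its edges is a leaf edge. This fails with probability at most
$\delta/b$. So there are at most $2\delta N$ stray edges in expectation. Discard each edge of $M$ that shares an
endpoint with an edge from which a stray edge comes. We discard at most $4\delta N$ edges in expectation.

Suppose $e=uv\in M$ is missed and is not discarded. Then no edge of $J$ comes from $e$. So $J$ equals the
greedy matching $J^\circ$ of the graph obtained from $F$ by deleting all edges that come from $e$. The matching
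$J^\circ$ is independent of the pairs drawn for $e$. No stray edge touches a clone of $u$ or $v$, and
$z<c-2\delta$ at both. Hence each of $u$ and $v$ has more than $2\delta b-1\ge\delta b$ open clones $a$ with
$a_1$ unmatched in $J^\circ$. Since $J$ is maximal, no pair drawn for $e$ consists of two such clones.
Conditioned on $J^\circ$, this has probability at most $(1-\delta^2)^{\delta^{-3}}\le\delta$. As $|M|\le N$, the
expected number of missed edges is at most $5\delta N$.
\end{proof}

\section{Missing Proofs}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:balanced}]
Start with all multiplicities zero. While possible, increment an edge with $g(u)+g(v)\le b-2$, or decrement an
edge of positive multiplicity with $g(u)+g(v)\ge b+1$. Each step increases
$\sum_v\big((b-\frac12)g(v)-g(v)^2\big)$ by at least $1$, and this sum is $O(Nb^2)$. After a step, only the
$O(\beta)$ edges at its two endpoints need to be checked again. The total time is $O(Nb^2\beta)$.
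\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:edcs}]
Each vertex keeps a recorded value of its degree in $H$. When the true degree differs from it by at least
$\delta\beta/20$, the vertex updates the record and puts all its edges in a queue. Newly inserted edges are
queued too. After each update we process the queue until it is empty. A dequeued edge $uv\notin H$ is added to
$H$ if $d(u)+d(v)<(1-0.6\delta)\beta$. A dequeued edge $uv\in H$ is removed if $d(u)+d(v)>(1-0.4\delta)\beta$.

Since $\delta\beta\ge20$, just after an edge is processed its degree sum is at most $(1-0.4\delta)\beta$ if it is
in $H$, and at least $(1-0.6\delta)\beta$ if it is not. Until it is queued again, the sum changes by less than
$0.2\delta\beta$. So $H$ is a $(\beta,\delta)$-EDCS whenever the queue is empty.

Consider the potential $(2-\delta)\beta|H|-\sum_vd(v)^2$. Each change made by the algorithm raises it by at least
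$0.2\delta\beta-2\ge0.1\delta\beta$. Each update lowers it by at most $2\beta$. It starts at $0$, and after $U$
updates it is at most $2\beta U$. So there are $O(U/\delta)$ changes to $H$. They cause $O(U/(\delta^2\beta))$
record updates, each of which queues at most $D$ edges.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKL} S.~Assadi, S.~Khanna, and Y.~Li. The stochastic matching problem with (very) few queries.
In \emph{EC}, 2016.

\bibitem{ABR} A.~Azarmehr, S.~Behnezhad, and M.~Roghani. Fully dynamic matching: $(2-\sqrt2)$-approximation
in polylog update time. In \emph{SODA}, 2024.

\bibitem{BGS} S.~Baswana, M.~Gupta, and S.~Sen. Fully dynamic maximal matching in $O(\log n)$ update time
(corrected version). \emph{SIAM J. Comput.}, 47(3), 2018.

\bibitem{Beh21} S.~Behnezhad. Time-optimal sublinear algorithms for matching and vertex cover. In
\emph{FOCS}, 2021.

\bibitem{Beh23} S.~Behnezhad. Dynamic algorithms for maximum matching size. In \emph{SODA}, 2023.

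\bibitem{BK} S.~Behnezhad and S.~Khanna. New trade-offs for fully dynamic matching via hierarchical EDCS. In
\emph{SODA}, 2022.

\bibitem{BLM} S.~Behnezhad, J.~{\L}{\k{a}}cki, and V.~Mirrokni. Fully dynamic matching: Beating
2-approximation in $\Delta^\epsilon$ update time. In \emph{SODA}, 2020.

\bibitem{BS15} A.~Bernstein and C.~Stein. Fully dynamic matching in bipartite graphs. In \emph{ICALP}, 2015.

\bibitem{BS16} A.~Bernstein and C.~Stein. Faster fully dynamic matchings with small approximation ratios. In
\emph{SODA}, 2016.

\bibitem{BKS} S.~Bhattacharya, P.~Kiss, and T.~Saranurak. Dynamic $(1+\epsilon)$-approximate matching size in
truly sublinear update time. In \emph{FOCS}, 2023.

\bibitem{BKSW} S.~Bhattacharya, P.~Kiss, T.~Saranurak, and D.~Wajc. Dynamic matching with better-than-2
approximation in polylogarithmic update time. In \emph{SODA}, 2023.

\bibitem{DP} R.~Duan and S.~Pettie. Linear-time approximation for maximum weight matching. \emph{J. ACM},
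61(1), 2014.

\bibitem{Edm} J.~Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res. Nat. Bur.
Standards B}, 69, 1965.

\bibitem{EMR} G.~Even, M.~Medina, and D.~Ron. Distributed maximum matching in bounded degree graphs. In
\emph{ICDCN}, 2015.

\bibitem{GKK} A.~Goel, M.~Kapralov, and S.~Khanna. On the communication and streaming complexity of maximum
bipartite matching. In \emph{SODA}, 2012.

\bibitem{GGR} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and
approximation. \emph{J. ACM}, 45(4), 1998.

\bibitem{GSSU} F.~Grandoni, C.~Schwiegelshohn, S.~Solomon, and A.~Uzrad. Maintaining an EDCS in general
graphs: Simpler, density-sensitive and with worst-case time bounds. In \emph{SOSA}, 2022.

\bibitem{GP} M.~Gupta and R.~Peng. Fully dynamic $(1+\epsilon)$-approximate matchings. In \emph{FOCS}, 2013.

\bibitem{Kis} P.~Kiss. Deterministic dynamic matching in worst-case update time. In \emph{ITCS}, 2022.

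\bibitem{KW} D.~Kleitman and K.~Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.},
41(2), 1982.

\bibitem{OR} K.~Onak and R.~Rubinfeld. Maintaining a large matching and a small vertex cover. In
\emph{STOC}, 2010.

\bibitem{Sol} S.~Solomon. Fully dynamic maximal matching in constant update time. In \emph{FOCS}, 2016.

\bibitem{Zin} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In
\emph{ICML}, 2003.

\end{thebibliography}

\end{document}
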